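\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{fact}{Fact}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\p}{\mathfrak p}
\newcommand{\n}{\mathfrak n}
\newcommand{\m}{\mathfrak m}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fa}{\mathfrak a}
\newcommand{\U}{\mathcal U}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\EP}{\operatorname{EP}}
\newcommand{\pv}{\operatorname{p.v.}}
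\renewcommand{\Re}{\operatorname{Re}}

\title{On the equivariant Fried conjecture\\ for locally symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove Fried's identity between analytic torsion and the Ruelle zeta function for orientation-preserving isometries and Hecke correspondences of compact locally symmetric spaces of odd dimension.
Shen proved the non-equivariant case for connected groups.
Our main tool is the twisted Osborne formula.
For lattices outside the identity component, acyclicity has to be assumed on a finite cover.
We compute the defect in general, and find a locally symmetric $7$-manifold on which Fried's conjecture fails by a factor of $4$.
\end{abstract}

\tableofcontents

\section{Introduction}
Let $G\subset \mathrm{GL}_N(\R)$ be a closed subgroup which is stable under transposition and has finitely many connected components.
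Denote its identity component by $G^\circ$, its Cartan involution by $\theta$, and put $K=G^\theta$, $\g=\fk\oplus\p$.
Fix a $G$-invariant and $\theta$-invariant symmetric form on $\g$, positive on $\p$ and negative on $\fk$.
It makes $X=G/K$ a symmetric space.
For instance, $G$ may be the full isometry group of a symmetric space of noncompact type; flat factors are also allowed.
For $x\in G$ set
\[\delta(x)=\min\{\dim \p^k \mid k\in K\cap xG^\circ\}.\]
Since $\det_\p(-k)=(-1)^{\dim\p^k}$, this number is odd if $\dim X$ is odd and $x$ preserves the orientation, or if $\dim X$ is even and $x$ reverses it.

Let $\Gamma\subset G$ be a cocompact lattice, possibly with torsion, and $Z=\Gamma\backslash X$.
A \emph{correspondence} is a non-empty set $\Xi=\Gamma\Xi\Gamma\subset G$ with $\Xi/\Gamma$ finite.
We may and do assume that $\Xi$ and $G^\circ$ generate $G$.
The coefficients consist of
\begin{itemize}
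\item a finite-dimensional unitary representation $\sigma$ of $\Gamma$, together with endomorphisms $\sigma(\xi)$, $\xi\in\Xi$, such that $\sigma(\gamma\xi\gamma')=\sigma(\gamma)\sigma(\xi)\sigma(\gamma')$ (for $\Xi=\Gamma$ we take $\sigma$ itself);
\item a finite-dimensional representation $V\cong V\circ\theta$ of $G$, possibly trivial, on which the Casimir element is a scalar, with an admissible metric: $K$ acts unitarily and $\p$ by self-adjoint operators.
\end{itemize}
The Hecke operator $\Xi_*=\sum_{\xi\in\Xi/\Gamma}\xi$ acts on the $q$-forms on $Z$ with values in the flat bundle $\sigma\otimes V$, and commutes with the Hodge Laplacian $\Box_q$.
Omitting the zero eigenvalue, define the torsion by
\[\log T=-\frac12\,\frac{d}{dz}\Big|_{z=0}\sum_q(-1)^q q\,\tr\big(\Xi_*\Box_q^{-z}\big).\]

Every $\xi\in\Xi$ is semisimple; let $\ell_\xi$ be its minimal displacement on $X$.
If $\ell_\xi>0$, the axes of $\xi$ fill a symmetric subspace $\R\times Y_\xi$.
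Let $e(\xi)$ be the constant Euler density of $Y_\xi$, equal to $1$ when $Y_\xi$ is a point.
Writing $G_\xi$, $\Gamma_\xi$ for centralizers, put
\[\ind(\xi)=\frac{\vol(\Gamma_\xi\backslash G_\xi)\,e(\xi)}{\ell_\xi},\qquad
\log R(s)=\sum_{[\xi],\ \ell_\xi>0}\tr\sigma(\xi)\,\tr V(\xi)\,\ind(\xi)\,e^{-s\ell_\xi},\]
where $[\xi]$ runs over $\Gamma$-conjugacy classes in $\Xi$.
If $\Xi=\Gamma$ and $Z$ is an oriented manifold of odd dimension, the Gauss--Bonnet theorem identifies $\ind(\xi)$ with the Fuller index of the closed geodesics in the class $[\xi]$.
Then $R$ is Fried's zeta function, normalized as in \cite{Sh18}; see \cite[Lemma 5.3]{Fr87} and \cite[Sections 1.2 and 5.1]{Sh18}.
Write $S(s)=-\frac{d}{ds}\log R(s)$.

Our main result is the following identity.
\begin{thm}\label{thm:main}
Suppose $\delta\geqslant1$ on $\Xi$.
Then the series $S(s)$ converges for large $\Re s$, and extends to a meromorphic function on $\C$ with simple poles.
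If $H^*(\Gamma\cap G^\circ,\sigma\otimes V)=0$, then $S$ is holomorphic at $0$ and
\begin{equation}\label{eq:fried}
\log R(0):=\pv\int_0^\infty S(s)\,ds=2\log T.
\end{equation}
\end{thm}
The residues of $S$ involve eigenvalues of $\Xi_*$, so $R$ is multivalued in general.
The principal value is the mean of the continuations of $\log R$ just above and just below the real axis.
Without the cohomological hypothesis we have an exact formula.

\begin{thm}\label{thm:defect}
Suppose $\delta\geqslant 1$ on $\Xi$.
Let $N_c$, $c\in\R$, be the numbers \eqref{eq:Nc}, which are almost all zero.
As $s\downarrow0$,
\begin{equation}\label{eq:defect}
\pv\int_s^\infty S(r)\,dr=2\log T-\Big(N_0+\sum_cN_c\Big)\log s-\sum_{c\neq0}N_c\log|2c|+O(s).
\end{equation}
If $\Xi=\Gamma$, then $R$ is meromorphic on $\C$ and the left side is $\log|R(s)|$.
\end{thm}

\subsection{Applications}
When $\Gamma\subset G^\circ$, the hypothesis of Theorem \ref{thm:main} is ordinary acyclicity.
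\begin{cor}\label{cor:hecke}
Let $\dim X$ be odd, $\Gamma\subset G^\circ$, and $\Xi=\Gamma\xi\Gamma$, where $\xi\in G$ commensurates $\Gamma$ and preserves the orientation.
Then \eqref{eq:fried} holds whenever $H^*(Z,\sigma\otimes V)=0$.
In particular, it holds for all such $\Gamma$, $\xi$, $\sigma$ if no irreducible constituent of $V|_{G^\circ}$ is $\theta$-stable.
\end{cor}
The last assertion uses the vanishing theorem \cite[VII.6.7]{BW}.
If $\xi$ normalizes $\Gamma$, it is an isometry of $Z$ and $T$ is its equivariant analytic torsion \cite{LR}.
Thus the corollary proves the equivariant Fried conjecture for these geodesic flows, together with its analogue for Hecke operators.

Fried \cite[p.~66]{Fr87} conjectured that $|R(0)|=T^2$ for acyclic orthogonal bundles on all closed locally homogeneous manifolds.
The constant in \eqref{eq:defect} shows that this fails even for locally symmetric ones.
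In particular, $\Gamma\cap G^\circ$ cannot be replaced by $\Gamma$ in Theorem \ref{thm:main}.
\begin{thm}\label{thm:example}
There are a closed oriented manifold $Z$, locally isometric to $\mathbb H^2\times\mathbb H^2\times\R^3$, and an acyclic character $\sigma:\pi_1(Z)\to\{\pm1\}$, such that $R$ is holomorphic at $0$ and $|R(0)|=4T^2$.
\end{thm}

We do not treat components with $\delta=0$.
There the torsion is trivial by Poincar\'e duality, while fixed points contribute to $R(0)$, as they do for Fuchsian groups \cite{Fr86b}.

\subsection{Existing results}
For $\Xi=\Gamma$ and connected $G$, Theorem \ref{thm:main} is known.
Fried \cite{Fr86} treated hyperbolic manifolds.
Following Moscovici and Stanton \cite{MS}, Shen \cite{Sh18} proved the general unitary case.
Orbifolds were added in \cite{SY}, and the representations $V$ in \cite{Sh21}.
The case of a finite-order isometry coming from $G^\circ$ can be extracted from the orbifold case.
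This does not apply to Hecke operators or to outer isometries.
The latter behave differently: the cyclic permutation of $(\mathbb H^3)^3$ has $\delta=1$ although $\delta(1)=3$, and such isometries occur in base change \cite{BL}.

Hochs and Saratchandran \cite{HoS} asked when an equivariant Fried identity holds.
They work with nondegenerate flows; we use the Fuller index and the torsion of $Z$, as in \cite{Fr87,Sh18}.
Suspension flows are treated in \cite{HP}, and a study of the Hecke version was announced in \cite{Ho}.
On locally symmetric spaces, Liu \cite{Liu} computed twisted orbital integrals and applied them to equivariant torsion, and Deitmar \cite{De98} considered Hermitian spaces.
Li \cite{Li} recently expressed equivariant $\eta$-invariants as zeta values.
We know of no earlier proof of Corollary \ref{cor:hecke}.
Becker and Lawton \cite{BeL} found counterexamples to Fried's later conjecture in variable negative curvature; their metrics are perturbations of hyperbolic ones.

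Our starting point is Huang's twisted Osborne formula \cite{Hu}, which extends a theorem of Hecht and Schmid \cite{HS}.
It says that on contracting elements a twisted character is computed by $\n$-homology.
Huang assumes that the automorphism preserves a splitting, which we cannot arrange.
So we prove the version we need, by an argument modelled on Casselman's $p$-adic one \cite{Ca}.
The comparison of zeta functions with determinants on virtual bundles, and the use of $\n$-homology at $s=0$, come from \cite{MS,Sh18,Sh21}.
Pairing Osborne's formula with Euler--Poincar\'e functions is an idea from \cite{Ju,De00}.

\subsection{Organization}
Section \ref{sec:prelim} constructs the class functions $E_c$ on $K$ which replace Shen's virtual bundles.
Section \ref{sec:reduction} derives Theorems \ref{thm:main} and \ref{thm:defect} from Propositions \ref{prop:poisson} and \ref{prop:mult}.
The first proposition is proved in Section \ref{sec:orbital} by computing orbital integrals.
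The second is proved in Section \ref{sec:osborne} from the Osborne formula.
Section \ref{sec:example} contains the example.

\section{Preliminaries}\label{sec:prelim}
Here we fix notation, state the results we quote, and construct the functions $E_c$.

\subsection{Notation}
Haar measures on $G$ and on its reductive subgroups give volume $1$ to a maximal compact subgroup and induce the Riemannian measure on the quotient.
We write $O_x(f)=\int_{G_x\backslash G}f(y^{-1}xy)\,dy$.
Let $\Delta\in Z(\g)$ be the Casimir element, with the sign that makes it nonnegative on $L^2(X)$.
Let $\Delta_V$ be its value on $V$, and $\Box=\Delta-\Delta_V$.
By Kuga's lemma \cite[II.2]{BW}, $\Box$ induces $\Box_q$.

For a unit vector $H\in\p$, let $a_t=\exp tH$, let $L$ be the centralizer of $H$, and $K_H=K\cap L$.
Let $\p_\m$ be the orthogonal complement of $H$ in $\fl\cap\p$.
Put $M=K_H\exp\p_\m$ and $X_M=M/K_H$, so that $L=M\times\exp\R H$.
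Let $\n$ and $\bar\n$ be the sums of the negative and of the positive eigenspaces of $\ad H$.
Put
\[P=LN,\qquad \rho=-\tfrac12\tr(\ad H|_\n),\qquad D(l)=\det\nolimits_{\g/\fl}(1-l).\]
Let $L^-$ be the set of $l\in L$ whose eigenvalues on $\n$ have modulus less than $1$.
As $K_H$-modules, $\p\cong\R H\oplus\p_\m\oplus\n$.
For $k\in K_H$ and $t>0$ we have $|D(ka_t)|^{1/2}=e^{\rho t}\det_\n(1-ka_t)$.
A subscript $\mu$ on an $L$-module denotes the generalized $\mu$-eigenspace of $H$.

A semisimple element is either elliptic, that is, conjugate into $K$, or conjugate to some $ka_\ell$ with $k\in K_H$ and $\ell>0$.
In the second case its centralizer lies in $L$, and $Y_\xi$ is the fixed set of $k$ in $X_M$.
We then also write $e(k)$ for $e(\xi)$.

\subsection{Quoted results}
An element $x$ is \emph{regular} if it is semisimple and $\dim\g^x$ is minimal on its component; then $\g^x$ is abelian.
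An element of $L^-$ is regular in $G$ if and only if it is regular in $L$.
The first two facts apply to $L$ and $M$ as well as to $G$.

\begin{fact}[{\cite[Theorems 2.1.1 and 2.4.1]{Bo}}]\label{fact:char}
The character $\Theta_\pi$ of a Harish-Chandra module is a locally integrable function, analytic on the regular set.
If $\pi$ is irreducible, there is a non-zero polynomial $\mathsf p$, depending only on $\pi$ and $H$, such that $\mathsf p(d/dt)$ annihilates
$t\mapsto\det_\n(1-la_t)\,\Theta_\pi(la_t)$, $t\geqslant0$, for every regular $l\in L^-$.
\end{fact}
The second assertion is the radial part formula applied along the ray $la_t$.
On this ray the Weyl denominator is a constant times $e^{\rho t}\det_\n(1-la_t)$, and $H$ is integral over the image of $Z(\g)^G$.

\begin{fact}[{\cite{HC,Re}}]\label{fact:orbital}
Let $f\in C_c^\infty(G)$.
If its orbital integrals vanish at the regular points near a semisimple $x$, then $O_x(f)=0$.
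If they vanish at almost all regular points of an invariant measurable set $\Omega$, then $\int_\Omega f\Theta=0$ for every invariant locally integrable $\Theta$.
\end{fact}
These are Harish-Chandra's limit formula, after descent to $G_x^\circ$, and Weyl's integration formula.

\begin{fact}[{\cite{CO}}]\label{fact:CO}
There is a homomorphism $\gamma:Z(\g)\to Z(\fl)$ with $z-\gamma(z)\in\n\,\U(\g)$, and $Z(\fl)$ is finite over its image.
For any $\g$-module $W$, the element $z$ acts on $H_q(\n,W)$ as $\gamma(z)$.
\end{fact}

\begin{fact}[{\cite{SR,VZ}}]\label{fact:SR}
Let $V_0$ be an irreducible finite-dimensional representation of $G^\circ$.
An irreducible unitary representation $\pi_0$ of $G^\circ$ with the infinitesimal character of $V_0^*$ has $H^*(\g,\fk;\pi_0\otimes V_0)\neq0$.
\end{fact}

\subsection{Class functions}
For a unit vector $H$ and $c\in\R$, let $\eta_c$ be the virtual $M$-module $\sum_r(-1)^rH_r(\n,V)_{-\rho-c}$.
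Its terms inherit admissible metrics from $\Lambda^\bullet\n\otimes V$.
We denote its character by the same letter.
For $k\in K_H$,
\begin{equation}\label{eq:eta}
e^{\rho t}\det\nolimits_\n(1-ka_t)\,\tr V(ka_t)=\sum_c\eta_c(k)\,e^{-ct}.
\end{equation}
Let $\omega$ be the characteristic function of $\{\delta\geqslant1\}$.
It is a class function on $G/G^\circ$.
Call $H$ \emph{special} if $\omega(k)\det_{\p_\m}(1-k)\ne0$ for some $k\in K_H$.

\begin{lem}\label{lem:E}
\begin{enumerate}
\item There are finite linear combinations $E_c=\omega E_c$ of characters of $K$, zero for almost all $c$, such that for every unit vector $H$ and $k\in K_H$,
\begin{equation}\label{eq:E}
E_c(k)=\omega(k)\det\nolimits_{\p_\m}(1-k)\,\eta_c(k).
\end{equation}
They satisfy $E_{-c}=E_c$ and $\sum_cE_c=-\omega\,\tr V\sum_q(-1)^qq\,\tr\Lambda^q\p$.
\item Special vectors form finitely many $K$-orbits.
If $\omega(k)e(k)\ne0$ for some $k\in K_H$, then $H$ is special.
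\item If $H$ is special, then $\m$ acts trivially on $\Lambda^{\mathrm{top}}\n$, and the Casimir element $\Delta_M$ acts on $H_r(\n,V)_{-\rho-c}$ by $\Delta_V+c^2-\rho^2$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Fix $k_0\in K$ and a maximal torus $T_0$ of its centralizer in $K^\circ$.
Every element of $K^\circ k_0$ is conjugate into $T_0k_0$ \cite{Se}.
Let $\fa\subset\p$ be the subspace fixed by $T_0$ and $k_0$.
A generic $k\in T_0k_0$ has $\p^k=\fa$, so $\dim\fa=\delta(k_0)$.
The space $[\fa,\fa]$ lies in the Lie algebra of $T_0$ and is orthogonal to it.
Hence $\fa$ is abelian, and $\g^k$ has real rank at least $\delta(k)$ for every $k\in K$.

For a unit vector $H\in\p^k$, we have $\det_{\p_\m}(1-k)\neq0$ exactly when $\R H$ is maximal abelian in $\p^k$, that is, when $\g^k$ has real rank one.
In that case the unit vectors of $\p^k$ are conjugate up to sign under the centralizer of $k$ in $K$.
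Applying $\theta$ and using $V\cong V\circ\theta$, we see that \eqref{eq:eta} is unchanged when $H$ is replaced by $-H$.
So the right side of \eqref{eq:E} depends only on $k$.
It defines a class function $E_c$, which we extend by zero to the components with $\delta=0$.
It also vanishes where $\delta\geqslant2$.

If $\delta(k_0)=1$, we may take $H\in\fa$ on all of $T_0k_0$.
Thus $E_c|_{T_0k_0}$ is a trigonometric polynomial, and is zero for almost all $c$.
By Weyl's integration and character formulas for the component $K^\circ k_0$ (see \cite{We}), $E_c$ is orthogonal to almost all irreducible characters.
Hence it is a finite combination of them.

Replacing $t$ by $-t$ multiplies the left side of \eqref{eq:eta} by $\det_\n(-k)$.
If $\omega(k)\det_{\p_\m}(1-k)\ne0$, then $\det_{\p_\m}(-k)=1$ and $\det_\p(-k)=(-1)^{\delta(k)}=-1$, so $\det_\n(-k)=1$.
This gives $E_{-c}=E_c$.
Finally, put $t=0$ in \eqref{eq:eta} and use
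\[\det\nolimits_{\p_\m\oplus\n}(1-k)=-\frac d{dx}\Big|_{x=1}\det\nolimits_\p(1-xk)=-\sum_q(-1)^qq\,\tr\Lambda^q\p(k).\]

(2) By the above, a special vector is conjugate to a generator of the line $\fa$ attached to a component with $\delta=1$.
If $e(k)\neq0$, the Pfaffian does not vanish identically on the holonomy algebra of the fixed set.
So some $Y\in\fk\cap\m^k$ is invertible on $\p_\m^k$.
For small $\epsilon>0$, the element $k\exp\epsilon Y$ then has no fixed vector in $\p_\m$.

(3) The linear form $Y\mapsto\tr(\ad Y|_\n)$ on $\p_\m$ is $K_H$-invariant, hence zero.
It also vanishes on the compact part of $\m$.
Therefore $\gamma(\Delta)=\Delta_M-(H+\rho)^2+\rho^2$, and Fact \ref{fact:CO} applies.
\end{proof}

\section{Reduction}\label{sec:reduction}
In this section we state two propositions and deduce Theorems \ref{thm:main} and \ref{thm:defect} from them.
We assume $\delta\geqslant1$ on $\Xi$.

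\subsection{Multiplicities}
Decompose $L^2(\Gamma\backslash G,\sigma)=\widehat\bigoplus_\pi \mathcal M_\pi\otimes\pi$ into irreducible unitary representations.
The operator $\Xi_*$ is bounded and acts on the finite-dimensional spaces $\mathcal M_\pi$.
Let $\Box_\pi$ be the value of $\Box$ on $\pi$.
Write $E_c=\sum_\tau b_\tau\tr\tau$, and set
\[n_c(\pi)=\sum_\tau b_\tau\dim(\pi\otimes\tau)^K,\qquad
N_c(\lambda)=\sum_{\Box_\pi=\lambda}\tr(\Xi_*|_{\mathcal M_\pi})\,n_c(\pi).\]
The $\lambda$ with $N_c(\lambda)\neq0$ are eigenvalues of finitely many operators of Laplace type on $Z$.
So they are bounded below, and $\sum_{\lambda\leqslant\Lambda}|N_c(\lambda)|$ grows polynomially in $\Lambda$.

For an even $\varphi\in C_c^\infty(\R)$ put $h_\varphi(z)=\int\varphi(t)\cos(t\sqrt z)\,dt$.
For $\xi\in\Xi$ conjugate to $ka_\ell$ with $\ell>0$, put
\[w(\xi)=\tr\sigma(\xi)\vol(\Gamma_\xi\backslash G_\xi)\,e(\xi),\qquad w_c(\xi)=w(\xi)\,\eta_c(k)\,|D(ka_\ell)|^{-1/2}.\]

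\begin{prop}\label{prop:poisson}
There are even distributions $I_c=I_{-c}$ on $\R$, supported at $0$, such that
\begin{equation}\label{eq:poisson}
\sum_\lambda N_c(\lambda)\,h_\varphi(\lambda-c^2)=I_c(\varphi)+\sum_{[\xi],\ \ell_\xi>0}w_c(\xi)\,\varphi(\ell_\xi).
\end{equation}
Only finitely many classes have $\ell_\xi\leqslant r$, and $\sum_{0<\ell_\xi\leqslant r}|w(\xi)|=O(e^{Cr})$.
Moreover,
\begin{equation}\label{eq:sumN}
\sum_cN_c(\lambda)=-\sum_q(-1)^qq\,\tr\big(\Xi_*|_{\ker(\Box_q-\lambda)}\big).
\end{equation}
\end{prop}

Let $\Pi_V$ be the set of irreducible unitary representations of $G$ which have an infinitesimal character in common with $V^*$.
They satisfy $\Box_\pi=0$.

\begin{prop}\label{prop:mult}
Let $\pi$ be an irreducible unitary representation of $G$.
\begin{enumerate}
\item If $\Box_\pi=0$ and $n_c(\pi)\neq0$ for some $c$, then $\pi\in\Pi_V$.
\item If $\omega=1$, then $2n_c(\pi)\in\Z$, and $n_c(\pi)\in\Z$ unless $\Box_\pi=c^2$.
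\end{enumerate}
\end{prop}
The numbers in Theorem \ref{thm:defect} are
\begin{equation}\label{eq:Nc}
N_c:=N_c(0)=\sum_{\pi\in\Pi_V}\tr(\Xi_*|_{\mathcal M_\pi})\,n_c(\pi).
\end{equation}

\subsection{Determinants}
By Lemma \ref{lem:E}(2), only finitely many orbits of vectors $H$ occur among the $\xi$ with $w(\xi)\ne0$.
Also the positive lengths are bounded away from $0$.
Hence $|w_c(\xi)|\leqslant C|w(\xi)|$.
The growth estimates now allow us to apply \eqref{eq:poisson} to the Gaussian $\varphi_u(t)=(4\pi u)^{-1/2}e^{-t^2/4u}$, by truncation.
We get
\[\sum_\lambda N_c(\lambda)e^{-u(\lambda-c^2)}=\sum_{j=0}^{j_0}\beta_{c,j}\,u^{-j-1/2}+\sum_{[\xi]}w_c(\xi)\varphi_u(\ell_\xi),\qquad \beta_{-c,j}=\beta_{c,j}.\]
The last sum is $O(u^\infty)$ as $u\to0$.
So for large $x$ we can define
\[\mathcal L_c(x)=-\frac d{dz}\Big|_{z=0}\sum_\lambda N_c(\lambda)(\lambda+x)^{-z}.\]
Multiply the heat identity by $u^{z-1}e^{-us^2}/\Gamma(z)$, integrate, and differentiate at $z=0$.
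Since $\int_0^\infty e^{-us^2}\varphi_u(\ell)\,du/u=e^{-s\ell}/\ell$, we obtain for large $s$
\[\sum_{[\xi]}w_c(\xi)\frac{e^{-s\ell_\xi}}{\ell_\xi}=-\mathcal L_c(s^2-c^2)-A_c(s),\qquad
A_c(s)=\sum_j\beta_{c,j}\,\Gamma(-j-\tfrac12)\,s^{2j+1}.\]
By \eqref{eq:eta}, $w(\xi)\tr V(\xi)=\sum_cw_c(\xi)e^{-c\ell_\xi}$.
Replacing $s$ by $s+c$ and summing over $c$ therefore gives
\begin{equation}\label{eq:det}
\log R(s)=-A(s)-\sum_c\mathcal L_c(s^2+2cs),\qquad A(s)=\sum_cA_c(s+c).
\end{equation}
The polynomials $A_c=A_{-c}$ are odd, so $A(0)=0$.
For every $\Lambda>0$,
\begin{equation}\label{eq:split}
\mathcal L_c(x)=\sum_{\lambda\leqslant\Lambda}N_c(\lambda)\log(\lambda+x)+\mathcal L_c^\Lambda(x).
\end{equation}
Here $\mathcal L_c^\Lambda$ is defined like $\mathcal L_c$ from the $\lambda>\Lambda$.
Its Mellin representation shows that it is holomorphic for $\Re x>-\Lambda$.

\subsection{Proof of the main theorems}
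\begin{proof}[Proof of Theorem \ref{thm:defect}]
By \eqref{eq:det} and \eqref{eq:split}, $S$ is meromorphic on $\C$ with simple poles.
The pair $(c,\lambda)$ contributes the residue $N_c(\lambda)$ at each root of $s^2+2cs+\lambda$, counted with multiplicity.
Take $\Lambda$ larger than all the $c^2$ that occur.
For $s>0$ away from the poles,
\[\pv\int_s^\infty S(r)\,dr=-A(s)-\sum_c\Big(\sum_{\lambda\leqslant\Lambda}N_c(\lambda)\log|s^2+2cs+\lambda|+\mathcal L_c^\Lambda(s^2+2cs)\Big).\]
As $s\downarrow0$, the terms with $\lambda=0$ are
\[-\sum_cN_c\log|s(s+2c)|=-\Big(N_0+\sum_cN_c\Big)\log s-\sum_{c\ne0}N_c\log|2c|+O(s).\]
The other terms are smooth at $s=0$, with value
\[-\sum_c\Big(\sum_{0\ne\lambda\leqslant\Lambda}N_c(\lambda)\log|\lambda|+\mathcal L^\Lambda_c(0)\Big).\]
By \eqref{eq:sumN}, the negative $\lambda$ cancel in this sum, and what remains is $2\log T$.

If $\Xi=\Gamma$, then $G=\Gamma G^\circ$, so $\omega=1$; also $\Xi_*=1$.
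By Proposition \ref{prop:mult}(2) all residues of $S$ are integers.
Thus $R$ is meromorphic, and the principal value is $\log|R(s)|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The continuation of $S$ has just been proved.
The $(\g,\fk)$-cohomology of the smooth vectors of $L^2(\Gamma\backslash G,\sigma)$, with coefficients in $V$, is a sum of copies of $H^*(\Gamma\cap G^\circ,\sigma\otimes V)$ \cite[Chapter VII]{BW}.
If this vanishes, Fact \ref{fact:SR} gives $\mathcal M_\pi=0$ for all $\pi\in\Pi_V$.
By \eqref{eq:Nc}, all $N_c$ vanish.
So $S$ has no pole at $0$, and \eqref{eq:defect} becomes \eqref{eq:fried}.
\end{proof}

\section{Orbital integrals}\label{sec:orbital}
This section proves Proposition \ref{prop:poisson}.
We fix $c$ and an even $\varphi\in C_c^\infty(\R)$.

\subsection{Test functions}
Let $\tau$ be a representation of $K$.
By finite propagation speed, the operator $h_\varphi(\Box-c^2)$ on $G\times_K\tau$ is right convolution with an element of $C_c^\infty(G,\operatorname{End}\tau)$.
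Let $f_\tau\in C_c^\infty(G)$ be the trace of this element, and put $f=\sum_\tau b_\tau f_\tau$.
Then $f$ is invariant under conjugation by $K$, and
\begin{equation}\label{eq:spectral}
\tr\pi(f)=n_c(\pi)\,h_\varphi(\Box_\pi-c^2).
\end{equation}
If $\varepsilon$ is a representation of $G/G^\circ$, then $f_{\tau\otimes\varepsilon}=f_\tau\tr\varepsilon$.
So multiplying a class function on $K$ by $\omega$ multiplies its test function by $\omega$.
In particular $f=\omega f$.

\subsection{Euler--Poincar\'e functions}
Let $\eta$ be a finite-dimensional representation of $M$ with an admissible metric.
Let $\Box_\eta$ be the Hodge Laplacian on $\eta$-valued forms on $X_M$.
For $h=h_\varphi$, let $F_{\eta,h}\in C_c^\infty(M)$ be the supertrace of the convolution kernel of $h(\Box_\eta)$.
Results of the following kind are well known; compare \cite{La}.

\begin{lem}\label{lem:EP}
For $k\in K_H$ we have $O^M_k(F_{\eta,h})=h(0)\,e(k)\,\eta(k)$.
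The orbital integrals at non-elliptic semisimple elements vanish.
For a Harish-Chandra module $W$ of $M$,
\[\tr W(F_{\eta,h})=h(0)\sum_i(-1)^i\dim H^i(\m,K_H;W\otimes\eta).\]
\end{lem}
\begin{proof}
By linearity assume $h(0)=1$.
Then $B=h(\Box_\eta)$ is a chain map, and $1-B=dQ+Qd$ with $Q=d^*(1-h(\Box_\eta))/\Box_\eta$.
The operator $Q$ is convolution with a compactly supported distribution.
The same identity holds on the finite-dimensional complex that computes $H^*(\m,K_H;W\otimes\eta)$, which gives the last assertion.

Take any other $h'$ of the same type with $h'(0)=1$.
The flat bundle is $X_M\times\eta$, so $B'=h'(\Box_{\C})\otimes1$ is another invariant chain map.
It has a homotopy $Q'$ of the same kind, and the supertrace of its kernel is $F_{\C,h'}\cdot\eta$.
Now
\[B-B'=d(BQ'-QB')+(BQ'-QB')d,\]
and $BQ'-QB'$ has a smooth compactly supported kernel.
An orbital integral is an invariant distribution, so it vanishes on the supertrace of this supercommutator.
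Hence $O^M_m(F_{\eta,h})=\eta(m)\,O^M_m(F_{\C,h'})$ for every semisimple $m$ and every $h'$.

If $m$ is not elliptic, choose $h'$ with propagation less than the minimal displacement of $m$; the integral is then zero.
If $m=k$, take for $h'$ the normalized transform of $\chi\varphi_u$, where $\chi$ is a fixed cutoff equal to $1$ near $0$.
Its kernel has fixed support, and differs from the heat kernel by $O(u^\infty)$.
By the local Lefschetz theorem for the de Rham complex \cite{Gi}, the supertrace of $k$ times the heat kernel converges as $u\to0$ to the Euler density of the fixed set.
So $O_k^M(F_{\C,h'})=e(k)$.
\end{proof}

\subsection{Descent}
Let $f^P\in C_c^\infty(L)$ be the normalized constant term of $f$ along $P$.
Since $G=KNL$, for $x=ka_\ell$ with $\ell>0$ we have the usual descent formula
\[O_x(f)=|D(x)|^{-1/2}O^L_x(f^P).\]

\begin{lem}\label{lem:descent}
For $k\in K_H$ and $\ell>0$,
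\begin{equation}\label{eq:descent}
O^L_{ka_\ell}(f^P)=\omega(k)\,e(k)\,\eta_c(k)\,\varphi(\ell).
\end{equation}
\end{lem}
\begin{proof}
On $N$-invariant sections, twisted by the square root of the modulus character, $\Delta$ acts as $\Delta_L+|\rho_P|^2$.
Here $\rho_P$ is the usual half sum of roots.
Hence $f_\tau^P$ is the trace of the kernel of $h_\varphi(\Delta_L+|\rho_P|^2-\Delta_V-c^2)$ on $L\times_{K_H}\tau$.
In particular, $f^P$ depends only on $E_c|_{K_H}$.
If $H$ is not special, both sides of \eqref{eq:descent} vanish by Lemma \ref{lem:E}.

Let $H$ be special.
By Lemma \ref{lem:E}(3) and Kuga's lemma, $|\rho_P|=\rho$, and on $\eta_c$-valued forms
\[\Delta_L+\rho^2-\Delta_V-c^2=\Box_{\eta_c}-\partial_t^2.\]
By \eqref{eq:E}, $f^P$ is $\omega$ times the supertrace of the kernel of $h_\varphi(\Box_{\eta_c}-\partial_t^2)$.
Take the Fourier transform in $t$.
The functions $z\mapsto h_\varphi(z+y^2)$ are again of the form $h_{\varphi'}$, by the Paley--Wiener theorem.
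So Lemma \ref{lem:EP} shows that the left side of \eqref{eq:descent} is
\[\omega(k)e(k)\eta_c(k)\cdot\frac1{2\pi}\int_\R h_\varphi(y^2)e^{-iy\ell}\,dy=\omega(k)e(k)\eta_c(k)\varphi(\ell).\qedhere\]
\end{proof}

\subsection{The trace formula}
Note first that the elliptic elements with $\delta\geqslant1$ form a null set.
Indeed, the map $(Y,k)\mapsto e^Yke^{-Y}$ on $\p\times K$ is singular wherever $\p^k\neq0$, so Sard's theorem applies.

\begin{proof}[Proof of Proposition \ref{prop:poisson}]
The composition of $\Xi_*$ with right convolution by $f$ has the kernel $\sum_{\xi\in\Xi}\sigma(\xi)f(x^{-1}\xi y)$.
Therefore
\begin{equation}\label{eq:trace}
\sum_\pi\tr(\Xi_*|_{\mathcal M_\pi})\tr\pi(f)=\sum_{[\xi]}\tr\sigma(\xi)\vol(\Gamma_\xi\backslash G_\xi)\,O_\xi(f).
\end{equation}
As $\Xi$ is discrete and $\Gamma$ is cocompact, only finitely many classes have bounded $\ell_\xi$.
By \eqref{eq:spectral} and Lemma \ref{lem:descent}, \eqref{eq:trace} is \eqref{eq:poisson}, with $I_c(\varphi)$ the finite sum of the elliptic terms.
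The function $f$ is the same for $c$ and $-c$, so $I_{-c}=I_c$.

Suppose $\varphi$ vanishes near $0$, and let $\xi\in\Xi$ be elliptic.
By \eqref{eq:descent}, the orbital integrals of $f$ vanish at the non-elliptic regular points near $\xi$.
By continuity they vanish at all regular points near $\xi$.
Then $O_\xi(f)=0$ by Fact \ref{fact:orbital}.
Thus $I_c$ is supported at $0$.

Since $\omega=1$ on $\Xi$, the right side of \eqref{eq:trace} does not change when a test function is multiplied by $\omega$.
So the formula for $\sum_cE_c$ in Lemma \ref{lem:E}(1) gives \eqref{eq:sumN}.

For the growth estimate, use trivial $\sigma$ and a bi-$K$-invariant test function with values in $[0,1]$.
Take it equal to $1$ on elements moving the base point by at most $r+2$, and to $0$ beyond $r+3$.
The integral of the kernel over the diagonal is $O(e^{Cr})$.
If $\ell_\xi\leqslant r$, then $\xi$ moves the unit tube around its minimal set by at most $r+2$.
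The normal exponential map does not decrease volume, so the orbital integral at $\xi$ is bounded below by a positive constant.
Hence $\sum_{\ell_\xi\leqslant r}\vol(\Gamma_\xi\backslash G_\xi)=O(e^{Cr})$.
Finally, $e(\xi)$ and $\tr\sigma(\xi)$ are bounded.
\end{proof}

\section{Characters and \texorpdfstring{$\n$}{n}-homology}\label{sec:osborne}
We now prove an Osborne formula on all components of $G$, and deduce Proposition \ref{prop:mult}.
Fix an irreducible unitary representation $\pi$ of $G$ and a unit vector $H\in\p$.
Let $\pi^\infty$ and $\pi_K$ be the spaces of smooth and of $K$-finite vectors.
Let $\pi^m$ be the Sobolev spaces, with norms $\|\cdot\|_m$.
The inclusion $\pi^{m'}\subset\pi^m$ is of trace class when $m'-m$ is large.

\subsection{The Jacquet module}
Say that an element of $\U(\g)$ has \emph{depth} $r$ if $\Ad(a_t)$ multiplies it by $e^{-rt}$.
Let $\mathcal I_b$ be the right ideal generated by the elements of depth at least $b$.
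By the Poincar\'e--Birkhoff--Witt theorem, the generators may be taken in $\U(\n)$.
Let $W_b$ be the closure of $\mathcal I_b\pi^\infty$ in $\pi^\infty$; it is stable under $P$.
Let $J_b$ be the space of $K_H$-finite vectors in $\pi^\infty/W_b$.
The module $\pi_K/\n\pi_K$ is a Harish-Chandra module of $L$ \cite[Section 2]{HS}, and hence so is $\pi_K/\mathcal I_b\pi_K$.
The image of the latter in $\pi^\infty/W_b$ is dense, so it equals $J_b$.

By Fact \ref{fact:CO}, there is a non-zero polynomial $\mathsf p_0$ such that $\mathsf p_0(H)$ acts on $\pi^\infty$ as an element of $\n\,\U(\g)$.
If $Y\in\U(\n)$ has depth $r$, then $\mathsf p_0(H+r)Y=Y\mathsf p_0(H)$.
Consequently, modulo the annihilator of $\pi$,
\begin{equation}\label{eq:poly}
\prod_{b\leqslant r<b'}\mathsf p_0(H+r)\cdot\mathcal I_b\subset\mathcal I_{b'},
\end{equation}
where $r$ runs over the depths occurring in $\U(\n)$.
So the eigenvalues of $H$ on the kernel of $J_{b'}\to J_b$ have real part at most $C_1-b$, for a constant $C_1$.
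In particular, $(J_b)_\mu$ is independent of $b$ for large $b$.
Let $J$ be the direct sum of these stable eigenspaces.
It is a smooth variant of Casselman's Jacquet module.

An element of $\g$ of depth $r$ maps $W_b$ into $W_{b+r}$.
Thus $J$ is a $(\g,K_H)$-module, killed by the annihilator of $\pi$ in $Z(\g)$.
By Fact \ref{fact:CO}, $H$ has finitely many eigenvalues on $H_q(\n,J)$.
So $H_q(\n,J)$ is a Harish-Chandra module of $L$.

\begin{thm}\label{thm:osborne}
For every regular $l\in L^-$,
\[\det\nolimits_\n(1-l)\,\Theta_\pi(l)=\sum_q(-1)^q\,\Theta_{H_q(\n,J)}(l).\]
\end{thm}
This is trivial if $\n=0$.
Otherwise let $\kappa>0$ be the smallest depth in $\n$.
We prove the theorem by estimating one trace in two ways.

\subsection{Matrix coefficients}
The next lemma is a form of the usual asymptotic expansion; compare \cite[Chapter 15]{Wa}.
\begin{lem}\label{lem:decay}
For each $b>0$ there are $m$ and $C$ such that
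\[|\langle\pi(a_t)v,v'\rangle|\leqslant Ce^{-(b-1)t}\|v\|_m\|v'\|_m\qquad(v\in W_b,\ v'\in\pi^\infty,\ t\geqslant0).\]
\end{lem}
\begin{proof}
If $Y$ has depth $r$, then $\langle\pi(a_t)Yv,v'\rangle=e^{-rt}\langle\pi(a_t)v,Y^*v'\rangle$.
By \eqref{eq:poly}, $\mathsf p(H)$ acts as an element of $\mathcal I_b$ for some non-zero polynomial $\mathsf p$.
Since $\pi$ is unitary, for all $v\in\pi^\infty$ and suitable $m$ we get
\[\mathsf p(d/dt)\langle\pi(a_t)v,v'\rangle=O\big(e^{-bt}\|v\|_m\|v'\|_m\big).\]
Variation of constants gives
\[\langle\pi(a_t)v,v'\rangle=\sum_{\Re\mu>-b}\,\sum_j c_{\mu,j}(v,v')\,t^je^{\mu t}+O\big(e^{-(b-1)t}\|v\|_m\|v'\|_m\big),\]
where $\mu$ runs over roots of $\mathsf p$ and the $c_{\mu,j}$ are continuous.
For $v\in\mathcal I_b\pi^\infty$ the left side is $O(e^{-bt})$, so all $c_{\mu,j}(v,v')$ vanish.
By continuity they vanish for $v\in W_b$.
\end{proof}

\subsection{Two estimates for a trace}
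Let $g\in C_c^\infty(L)$ be $K_H$-finite on both sides.
Choose $\psi\in C_c^\infty(N)$ and $\bar\psi\in C_c^\infty(\bar N)$, of integral $1$ and invariant under conjugation by $K_H$.
We require the moments of $\bar\psi$ of orders $1,\dots,j-1$, in exponential coordinates, to vanish.
The convolution $\Phi=\psi*g*\bar\psi$ lies in $C_c^\infty(G)$.
Put
\[B_t=\pi(\Phi)\pi(a_t),\qquad \bar n_t=a_{-t}\bar na_t\quad(\bar n\in\bar N).\]
On the support of $\bar\psi$, the element $\bar n_t$ is within $O(e^{-\kappa t})$ of the identity.

\begin{lem}\label{lem:operator}
Given $b$, for sufficiently large $j$ we have $\tr B_t=\tr\big(g\,a_t|_{J_b}\big)+O(e^{-(b-1)t})$.
\end{lem}
\begin{proof}
Let $\mathsf e$ be the projector onto a finite set of $K_H$-types with $\pi(g)=\mathsf e\pi(g)\mathsf e$.
It commutes with $\pi(\psi)$, $\pi(\bar\psi)$ and $\pi(a_t)$, so $B_t=B_t\mathsf e$.
The space $\mathsf eJ_b$ is finite-dimensional.
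Lift a basis of it to vectors $v_i\in\pi^\infty$.
Let $\lambda_i$ be the continuous linear forms giving the coordinates of $\mathsf ev$ modulo $W_b$, and put $\Pi v=\sum_i\lambda_i(v)v_i$.
Then $\mathsf e-\Pi$ maps $\pi^\infty$ into $W_b$, and is bounded on $\pi^m$ for large $m$.

The adjoint of $\pi(\Phi)$ is smoothing.
So by Lemma \ref{lem:decay}, $B_t(\mathsf e-\Pi):\pi^m\to\pi^{m'}$ has norm $O(e^{-(b-1)t})$ for one fixed $m$ and all $m'$.
Its trace on $\pi^m$ satisfies the same bound.

It remains to consider $\tr(B_t\Pi)=\sum_i\lambda_i(B_tv_i)$.
We have
\[B_tv_i=\pi(\psi)\pi(g)\pi(a_t)\int\bar\psi(\bar n)\,\pi(\bar n_t)v_i\,d\bar n.\]
By Taylor's formula the integral is $v_i+O(e^{-\kappa jt})$ in $\pi^m$.
The norm of $\pi(a_t)$ on $\pi^m$ is $O(e^{C_mt})$, and $m$ does not depend on $j$.
So for large $j$, up to $O(e^{-bt})$, $\tr(B_t\Pi)$ is the trace of $\pi(\psi)\pi(g)\pi(a_t)$ on $\mathsf eJ_b$.
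The group $N$ acts trivially on the graded pieces of the filtration by the $W_r$.
Hence $\pi(\psi)$ may be omitted from this trace.
\end{proof}

\begin{lem}\label{lem:geometric}
Given $b$, for sufficiently large $j$ we have $\tr B_t=\int_Lg(l)\,\Theta_\pi(la_t)\,dl+O(e^{-bt})$.
\end{lem}
\begin{proof}
The conjugation map $G\times L^-\to G$ is a submersion, so $\Theta_\pi|_{L^-}$ is locally integrable.
The differential equation in Fact \ref{fact:char} then gives a constant $C_0$ such that, for every compact $\mathcal C\subset L$,
\begin{equation}\label{eq:growth}
\int_{\mathcal C}|\Theta_\pi(la_t)|\,dl=O(e^{C_0t})\qquad(t\to\infty).
\end{equation}
By conjugation invariance,
\[\tr B_t=\int\bar\psi(\bar n)\,\Omega_t(\bar n_t)\,d\bar n,\qquad
\Omega_t(\bar n)=\int_N\int_L\psi(n)g(l)\,\Theta_\pi(\bar n\,nl\,a_t)\,dl\,dn.\]
For $la_t\in L^-$, the element $nla_t$ is $N$-conjugate to $la_t$.
So $\Omega_t(1)=\int g(l)\Theta_\pi(la_t)\,dl$ for large $t$.

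We claim that for large $t$, $\Omega_t$ is smooth on a fixed neighbourhood of $1$, and each of its derivatives is $O(e^{C_0t})$.
Let $\epsilon\in\operatorname{End}\bar\n$ act on $\bar N$ through exponential coordinates.
For $p$ in a compact subset of $P$ and $(\bar n,\epsilon)$ near $(1,0)$, consider the condition
\[p':=\epsilon(\bar z)^{-1}\,\bar n\,p\,\bar z\in P,\qquad \bar z\in\bar N.\]
The map $\bar z\mapsto P\bar z$ is a local diffeomorphism onto $P\backslash G$.
So by the implicit function theorem there is a unique solution $\bar z$ near $1$, smooth in $(\bar n,\epsilon,p)$.
For $\bar n=1$ it gives $p'=p$.
Thus $p\mapsto p'$ is a smooth family of local diffeomorphisms close to the identity.

Take $\epsilon=\Ad(a_{-t})$ and $\bar y=a_{-t}\bar za_t$.
Then $\bar y^{-1}(\bar npa_t)\bar y=p'a_t$.
Changing variables from $p$ to $p'$ and integrating over $N$, we get
\[\Omega_t(\bar n)=\int_Lg_{\bar n,\epsilon}(l)\,\Theta_\pi(la_t)\,dl.\]
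Here $g_{\bar n,\epsilon}(l)$ is smooth in all variables and has fixed compact support in $l$.
The claim follows from \eqref{eq:growth}.
Taylor's formula and the moment conditions now give $\tr B_t=\Omega_t(1)+O(e^{(C_0-\kappa j)t})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:osborne}]
The two lemmas give, for every $b$,
\[\int g(l)\Theta_\pi(la_t)\,dl=\tr(g\,a_t|_{J_b})+O(e^{-(b-1)t}).\]
Apply this to the products of $g$ with the characters of the $H$-eigenspaces in $\Lambda^q\n$.
These products are again $K_H$-finite, and we obtain
\[\int g(l)\det\nolimits_\n(1-la_t)\Theta_\pi(la_t)\,dl=\sum_q(-1)^q\tr\big(g\,a_t|_{\Lambda^q\n\otimes J_b}\big)+O(e^{-(b-1)t}).\]
For $\Re\mu>C_1-b$ we have $(\Lambda^q\n\otimes J_b)_\mu=(\Lambda^q\n\otimes J)_\mu$.
The other eigenvalues contribute $O(e^{(C_1-b)t})$.
On each eigenspace, the Euler--Poincar\'e principle replaces the Koszul complex by its homology.
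Therefore
\[\int g(l)\Big(\det\nolimits_\n(1-la_t)\Theta_\pi(la_t)-\sum_q(-1)^q\Theta_{H_q(\n,J)}(la_t)\Big)dl\]
decays faster than any exponential.
By Fact \ref{fact:char} it is an exponential polynomial in $t$ as soon as $(\operatorname{supp}g)a_t\subset L^-$.
Hence it vanishes for these $t$.
By density of the $K_H$-finite functions, the theorem holds at $la_t$ for regular $l$ and large $t$.
For $l\in L^-$ both sides are exponential polynomials in $t\geqslant0$, so it holds at $l$.
\end{proof}

\subsection{Computation of the multiplicities}
Write $\omega=\sum_\varepsilon\omega_\varepsilon\tr\varepsilon$, where $\varepsilon$ runs over the irreducible representations of $G/G^\circ$.
For a virtual Harish-Chandra module $W$ of $M$, put
\[\EP(W)=\sum_\varepsilon\omega_\varepsilon\sum_i(-1)^i\dim H^i(\m,K_H;W\otimes\varepsilon).\]
This is an integer if $\omega=1$.

\begin{lem}\label{lem:formula}
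Let $\nu^2=c^2-\Box_\pi$.
Then, with $H$ running over the special vectors modulo $K$,
\begin{equation}\label{eq:formula}
n_c(\pi)\,(e^{\nu t}+e^{-\nu t})=\sum_H\sum_{q,\mu}(-1)^q\,e^{\mu t}\,\EP\big(H_q(\n,J)_{\mu-\rho}\otimes\eta_c\big).
\end{equation}
\end{lem}
\begin{proof}
Let $\varphi$ vanish near $0$.
By \eqref{eq:spectral}, $\tr\pi(f)$ is the integral over $t>0$ of $\varphi(t)$ times the left side of \eqref{eq:formula}.
We compute it in a second way.

For special $H$, let $U_H$ consist of the $ma_t$ with $t>0$ such that $m\in M$ fixes exactly one point of $X_M$.
This is an open invariant subset of $L^-$.
The hyperbolic part of $ma_t$ is $a_t$.
So conjugation embeds $G\times_LU_H$ into $G$ as an open set, with Jacobian $|D|$, and non-conjugate $H$ give disjoint sets.

If $ka_t$ is regular, the fixed set of $k$ in $X_M$ is flat, so $e(k)=0$ unless it is a point.
Recall also that $f=\omega f$, and that the elliptic elements with $\omega=1$ form a null set.
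By Lemma \ref{lem:descent}, the regular orbital integrals of $f$ vanish almost everywhere outside the above open sets.
Fact \ref{fact:orbital} and Theorem \ref{thm:osborne} give
\[\tr\pi(f)=\sum_H\int_{U_H}f^P\,|D|^{1/2}\,\Theta_\pi=\sum_H\int_{U_H}f^P\,\Psi_H,\]
where $\Psi_H(ma_t)=e^{\rho t}\sum_q(-1)^q\Theta_{H_q(\n,J)}(ma_t)$.

Choose $h$ with $h(0)=1$.
Let $g(ma_t)=\omega(m)F_{\eta_c,h}(m)\varphi(t)$ for $t>0$, and $g(ma_t)=0$ for $t\leqslant0$.
By Lemmas \ref{lem:EP} and \ref{lem:descent}, the regular orbital integrals of $g$ agree with those of $f^P$ on $U_H$, and vanish elsewhere.
So $\int_{U_H}f^P\Psi_H=\int_Lg\Psi_H$.
By the last formula of Lemma \ref{lem:EP}, the sum of these integrals is the integral over $t>0$ of $\varphi(t)$ times the right side of \eqref{eq:formula}.
Since $\varphi$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mult}]
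Part (2) follows by comparing the coefficients of $e^{\nu t}$ in \eqref{eq:formula}.

For (1), take $\nu=c$.
There are a special $H$ and degrees $q,r$ such that
\[H_q(\n,J)_{c-\rho}\otimes H_r(\n,V)_{-\rho-c}\]
has non-zero $(\m,\m\cap\fk)$-cohomology.
By Wigner's lemma \cite[I.4]{BW}, the first factor shares an infinitesimal character of $\m$ with the dual of the second.
By Poincar\'e duality and Lemma \ref{lem:E}(3), this dual is isomorphic, as an $\m$-module, to $H_{\dim\n-r}(\n,V^*)_{c-\rho}$.
The eigenvalues of $H$ also agree.
So $H_q(\n,J)$ and $H_{\dim\n-r}(\n,V^*)$ share an infinitesimal character of $\fl$.
By Fact \ref{fact:CO}, $\pi\in\Pi_V$.
\end{proof}

\section{A locally symmetric counterexample}\label{sec:example}
In this last section we prove Theorem \ref{thm:example}.
Here $V$ is trivial and $\Xi=\Gamma$.

\subsection{Construction}
Let $\Sigma$ be the genus $3$ curve $w^2=z^8+1$, with its metric of curvature $-1$.
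It has the commuting isometric involutions
\[\iota(z,w)=(z,-w),\qquad r(z,w)=(-1/\bar z,\ \bar w/\bar z^4).\]
The quotient $\Sigma/\iota$ is a sphere.
Both $r$ and $\iota r$ reverse the orientation and cover the antipodal map, so they have no fixed point.

On $Y=\Sigma\times\Sigma\times\R^3/\Z^3$, with points $(x_1,x_2;y_1,y_2,y_3)$, define isometries by
\begin{align*}
\iota_1&:(\iota x_1,x_2;\,y_1+\tfrac12,y_2,y_3),& r_1&:(rx_1,x_2;\,y_1,y_2,-y_3),\\
\iota_2&:(x_1,\iota x_2;\,y_1,y_2+\tfrac12,y_3),& r_2&:(x_1,rx_2;\,y_1,y_2,\tfrac12-y_3),\\
u&:(x_2,x_1;\,-y_2,y_1,y_3+\tfrac14).
\end{align*}
The first four are commuting involutions.
The element $u$ has order $4$, and conjugation by it exchanges the indices $1$ and $2$.
So they generate a group $\mathsf F\cong(\Z/2)^4\rtimes\Z/4$, which preserves the orientation.

This action is free.
Suppose $\iota_1^{a_1}\iota_2^{a_2}r_1^{b_1}r_2^{b_2}u^j$ has a fixed point, where $a_i,b_i\in\{0,1\}$ and $0\leqslant j\leqslant3$.
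The action on $\Sigma\times\Sigma$ forces $b_1=b_2=0$ if $j$ is even, and $b_1=b_2$ if $j$ is odd.
Then $y_3$ is translated by $j/4+b_1/2$, which forces $j=0$.
The action on $(y_1,y_2)$ now gives $a_1=a_2=0$.

Let $Z=Y/\mathsf F$.
Let $\sigma$ be the character of $\mathsf F$ with $\sigma(u)=-1$ and $\sigma(\iota_i)=\sigma(r_i)=1$.
Denote by $\alpha_1,\alpha_2$ the area forms of the two copies of $\Sigma$.
Since $\iota$ acts by $-1$ on $H^1(\Sigma)$,
\begin{equation}\label{eq:invariant}
H^*(Y)^{\langle\iota_1,\iota_2\rangle}=\C[\alpha_1,\alpha_2]/(\alpha_1^2,\alpha_2^2)\otimes\Lambda(dy_1,dy_2,dy_3).
\end{equation}
The invariants of $r_1$ and $r_2$ in this space are $\langle1,\ \alpha_1\alpha_2\,dy_3\rangle\otimes\Lambda(dy_1,dy_2)$.
On them $u$ has only the eigenvalues $1$ and $\pm i$.
Hence $H^*(Z,\sigma)=0$.

\subsection{The value at zero}
Let $\Gamma=\pi_1(Z)$, $G^\circ=\mathrm{PSL}_2(\R)^2\times\R^3$ and $G=\Gamma G^\circ$.
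To realize $G$ as a matrix group, use the adjoint representation on the first two factors.
Send $\R^3$ to $\operatorname{diag}(e^{\pm y_1},e^{\pm y_2},e^{\pm y_3})$, on which the signed permutations act by permutation matrices.
The component group is $G/G^\circ=\mathsf F/\langle\iota_1,\iota_2\rangle$, of order $16$.
The function $\delta$ is odd everywhere, so Theorem \ref{thm:defect} applies.

The cohomology of $\Gamma\cap G^\circ$ is \eqref{eq:invariant}, and consists of invariant forms.
By Fact \ref{fact:SR}, the only member of $\Pi_V$ in $L^2(\Gamma\backslash G,\sigma)$ is the character $\sigma$ of $G/G^\circ$, and it occurs once.
Thus $N_c=\int_KE_c(k)\sigma(k)\,dk$.

The components $1$, $r_1$, $r_2$, $r_1r_2$, $u^2r_1r_2$ have $\delta\geqslant3$ and contribute nothing.
The other eleven have $\delta=1$, and we evaluate \eqref{eq:E} on them.
\begin{itemize}
\item For $u^2r_i$, the vector $H$ lies in the $i$th hyperbolic plane, and $k=-1$ on the line $\n$ of depth $1$.
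On $\p_\m$, $k$ is a rotation of the other plane and $-1$ on $\R^3$.
\item For $u^{\pm1}r_i$, we have $H=(H_1+H_2)/\sqrt2$ with unit vectors $H_1,H_2$ in the two planes.
The space $\n$ has depth $1/\sqrt2$, and $k$ has eigenvalues $\pm i$ on it.
On $\p_\m$, $k$ is $-1$ on $H_1-H_2$ and has eigenvalues $-1,\pm i$ on $\R^3$.
\item For $u^2$, $u^{\pm1}$ and $u^{\pm1}r_1r_2$, the vector $H$ is along $y_3$, and $\n=0$.
\end{itemize}
The mean of $\det(1-k)$ over the rotations $k$ of a plane is $2$.
We obtain:
\[\begin{array}{c|c|c|c|c}
\text{components}&\text{number}&\sigma&\text{mean of }\det_{\p_\m}(1-k)&\sum_c\eta_ce^{-ct}\\\hline
u^2r_i&2&1&2\cdot8&e^{t/2}+e^{-t/2}\\
u^{\pm1}r_i&4&-1&2\cdot4&e^{t/\sqrt2}+e^{-t/\sqrt2}\\
u^2&1&1&4\cdot4&1\\
u^{\pm1},\ u^{\pm1}r_1r_2&4&-1&2\cdot2&1
\end{array}\]
Dividing by $16$ gives $N_{\pm1/2}=2$ and $N_{\pm1/\sqrt2}=-2$.
All other $N_c$, including $N_0$, are zero.
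So the coefficient of $\log s$ in \eqref{eq:defect} vanishes, and
\[\log|R(0)|=2\log T-4\log1+4\log\sqrt2=2\log T+\log4.\]
This proves Theorem \ref{thm:example}.\qed

\end{document}
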